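\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dg}[1]{\mathbf{#1}}
\newcommand{\op}[1]{\mathsf{#1}}
\newcommand{\lift}{\op{lift}}
\newcommand{\push}{\op{push}}
\newcommand{\rd}{\op{read}}
\newcommand{\clr}{\op{clear}}
\newcommand{\ask}{\op{ask}}
\newcommand{\fix}{\op{fix}}
\newcommand{\pay}{\op{pay}}
\newcommand{\chk}{\op{check}}
\newcommand{\cmp}[1]{\langle #1\rangle}
\newcommand{\res}{\upharpoonright}
\newcommand{\concat}{{}^\frown}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\dec}{dec}
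\DeclareMathOperator{\zero}{zero}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\visit}{\mathsf{visit}}

\title{On the rigidity of the recursively enumerable degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03D25, 03D35}
\keywords{r.e.~degrees, automorphism, biinterpretability, definability}

\begin{document}

\begin{abstract}
We prove that the partial order of the recursively enumerable (r.e.) Turing degrees has no automorphism other than the identity. We also prove that it is biinterpretable with first-order arithmetic without parameters, so that every r.e.~degree is definable. The proof attaches to each r.e.~set $C$ a finite system of inequalities between joins and meets, which has no solution above $C$ but has solutions above sufficiently many degrees that do not compute $C$.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{CLLPY}, Cai, Liu, Liu, Peng and Yang showed that the partial order $\cR$ of the recursively enumerable (r.e.) degrees contains no strong minimal pair: whenever $\dg a\nleq\dg b$, some nonzero $\dg x\le\dg a$ satisfies $\dg a\nleq\dg b\vee\dg x$. This reversed the claim of~\cite{BCLS}. A construction which copes with two sets of requirements breaks down at three, and the breakdown reappears as a first-order law of $\cR$. One wants to know how much about the enumeration of sets the partial order records in this way.

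The strongest possible answer is the \emph{biinterpretability conjecture} of Harrington and of Slaman and Woodin (see~\cite{Slaman,NSS}). It says that $\cR$ can define a copy of arithmetic, together with the map taking $e$ to the degree of $W_e$. It implies that $\cR$ is \emph{rigid}, that is, has no nontrivial automorphism. Nies, Shore and Slaman~\cite{NSS} proved the conjecture up to the double jump; in particular $\pi(\dg x)''=\dg x''$ for each automorphism $\pi$. Nies~\cite{Nies} proved a version with parameters for the degrees above any given nonzero degree. These results leave open whether any degree other than $\dg 0$ and $\dg 0'$ is fixed by all automorphisms. The rigidity of the structure of all Turing degrees was recently established in~\cite{OpenAI}. That proof relies on the Slaman--Woodin representation of an automorphism by a function on all reals, and we know of no way to confine it to the r.e.~sets.

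We settle both problems for $\cR$.

\begin{theorem}[Main]\label{thm:main}
The only automorphism of $\cR$ is the identity.
\end{theorem}

\begin{theorem}\label{thm:biint}
There is an interpretation of $(\omega,+,\times)$ in $\cR$ without parameters for which the map $e\mapsto\deg W_e$ is definable without parameters.
\end{theorem}

It follows that a relation on $\cR$ is definable if and only if its index set is arithmetical. In particular every r.e.~degree is definable, and $\cR$ is the prime model of its theory.

Both theorems come from a result about finite configurations. A \emph{system} consists of a finite set of variables, two of which are called $a$ and $b$, and finitely many \emph{rules}
\[
F_1\wedge\dots\wedge F_r\le H,
\]
where $r\ge1$ and $F_1,\dots,F_r,H$ are nonempty sets of variables. Given an r.e.~degree $\dg x_v$ for each variable $v$, let $\dg x_F=\bigvee_{v\in F}\dg x_v$. The rule is \emph{satisfied} if every r.e.~degree below all of $\dg x_{F_1},\dots,\dg x_{F_r}$ is below $\dg x_H$. The degrees form a \emph{solution} if all rules are satisfied and $\dg x_a\nleq\dg x_b$. The solution is \emph{above} $\dg d$ if every $\dg x_v\ge\dg d$.

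\begin{theorem}\label{thm:systems}
There is a recursive sequence of systems $(\cS_e)_{e\in\omega}$ with the following properties.
\begin{enumerate}
\item $\cS_e$ has no solution above $\deg W_e$.
\item Every r.e.~set is a disjoint union of r.e.~sets $D_0$ and $D_1$ such that, for all $e$ and $i$, if $W_e\nleq_T D_i$ then $\cS_e$ has a solution above $\deg D_i$.
\end{enumerate}
\end{theorem}

The rules of $\cS_e$ make the entry of a number into the set for $a$, unless the set for $b$ can foresee it, the last act of a game. The builder of the solution chooses a number $n$. His opponent, who supplies the functionals to be dealt with, chooses a number $N$. The builder must then verify, by running a machine, that some number $\le n$ enters $W_e$ at a stage $\ge N$. An opponent with oracle $W_e$ always wins. An opponent who cannot compute $W_e$ loses for some $n$.

Several ingredients have a history. That a meet can convert a change of a set at a large number into a change at a small one underlies the nonembedding theorems of Lachlan and Soare~\cite{LS} and of Ambos-Spies and Lerman~\cite{ASL}. That a critical triple forces as many alternating changes as an opponent demands goes back to Downey~\cite{Downey} and Weinstein; see Downey, Greenberg and Weber~\cite{DGW}. Our counters can lose part of their contents, and we overcome this by repeating a computation on a fixed budget, an idea from the theory of lossy counter machines (Mayr~\cite{Mayr}). The construction for part~(2) combines Sacks splitting, the minimal pair method~\cite{Lachlan}, and the correction of a meet by enumeration into it, as in Fejer~\cite{Fejer}. What we add is a way to force an arbitrary solution to execute a given program, and the use of this to identify a degree.

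The proofs of Theorems~\ref{thm:main} and~\ref{thm:systems} are self-contained. Theorem~\ref{thm:biint} also uses the theorem of Nies, which is stated in Section~\ref{sec:index}.

\section{Toward the construction}

\subsection{Preliminaries and conventions}
We follow the notation of Soare~\cite{Soare}. A computation at stage $s$ queries only numbers below $s$. When the oracle is a join of several sets, the use is a common strict bound on the numbers queried in each of them. The pairing function satisfies $\cmp{x,y}\ge x$. The letter $c$ ranges over $\{0,1\}$, and if a symbol is introduced with the subscript $c$, then its subscript is always read modulo~$2$. For sets of variables we write $\vee$ for union and $v$ for $\{v\}$.

\begin{lemma}[Lachlan~\cite{Lachlan}]\label{lem:lachlan}
A function recursive in each of the r.e.~sets $Y_1,\dots,Y_r$ is recursive in some r.e.~set which is recursive in each $Y_i$.
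\end{lemma}

\begin{proof}
Speed up the enumerations so that at stage $s$ the $r$ reductions converge and agree on all $n\le s$. Let $Z$ be the set of $\cmp{n,k}$ such that the common value at $n$ changes at least $k$ times. Then $Z$ is r.e.~and computes the function. Each $Y_i$ computes $Z$, because the common value does not change once the computation from $Y_i$ is correct.
\end{proof}

For the rest of this section fix $C=W_e$. Everything will be effective in $e$. Let $m_C(n)$ be the last stage at which a number $\le n$ enters $C$, or $0$ if there is none. Then $m_C$ is nondecreasing and $C$-recursive, and each function majorizing it computes $C$. The relation $m\le m_C(n)$ is r.e. Fix a Minsky machine, with counters $\op x_1,\dots,\op x_k$, which halts on input $(n,m,0,\dots,0)$ exactly when $m\le m_C(n)$.

\subsection{The program}
We first write a nondeterministic program with the counters $\op n,\op m,\op f,\op s,\op x_1,\dots,\op x_k$, all initially $0$. Its commands $\inc$, $\dec$ and $\zero$ add one to a counter, subtract one from it, and set it to $0$. There are also two \emph{challenges} $j=1,2$, whose commands $\op{Ask}^j$, $\op{Pay}^j$ and $\op{Check}^j$ do not affect the counters. A star denotes any number of repetitions. The program is
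\begin{multline*}
(\inc\op n)^*;\ \op{Ask}^1;\ (\inc\op m)^*;\ (\inc\op f)^*;\ \op{Ask}^2;\\
(\op{Test};\op{Pay}^2)^*;\ \op{Check}^2;\ (\dec\op m;\op{Pay}^1)^*;\ \op{Check}^1.
\end{multline*}
The subroutine $\op{Test}$ has three parts.
\begin{enumerate}
\item For $(\op z,\op x)=(\op n,\op x_1)$ and then for $(\op z,\op x)=(\op m,\op x_2)$, execute
\[
(\dec\op z;\inc\op s;\dec\op f;\inc\op x)^*;\ \zero\op z;\ (\dec\op s;\inc\op z)^*;\ \zero\op s.
\]
\item Follow the Minsky machine until it halts. An increment of $\op x$ is executed as $\dec\op f;\inc\op x$. At a conditional decrement of $\op x$, either execute $\dec\op x;\inc\op f$ and take the nonzero branch, or execute $\zero\op x$ and take the zero branch.
\item For each $\op x=\op x_i$, execute $(\dec\op x;\inc\op f)^*;\ \zero\op x$.
\end{enumerate}

Next we replace each counter $\op z$ by a \emph{register} $\op Z$, with operations $\op{Clear}$, $\op{Inc}$ and $\op{Dec}$, and we add a spare register $\op T$. The program now begins by clearing all registers. The commands $\dec\op z$ and $\zero\op z$ become $\op{Dec}\,\op Z$ and $\op{Clear}\,\op Z$, and $\inc\op z$ becomes
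\[
\op{Clear}\,\op T;\ (\op{Dec}\,\op Z;\op{Inc}\,\op T)^*;\ \op{Clear}\,\op Z;\ (\op{Dec}\,\op T;\op{Inc}\,\op Z)^*;\ \op{Inc}\,\op Z.
\]
The point is that the operations on any one register now follow the pattern $(\op{Clear}\ \op{Inc}^*\,\op{Dec}^*)^*$.

Finally we expand everything into \emph{instructions}. Each register and each challenge has its own copy of the instructions that concern it.
\begin{align*}
\op{Clear}&=\lift_1;\clr;\lift_0, & \op{Ask}&=\ask;\fix;\ask,\\
\op{Inc}&=\push_1;\lift_1;\push_0;\lift_0, & \op{Pay}&=\pay_0\text{ or }\pay_1,\\
\op{Dec}&=\rd_0;\rd_1, & \op{Check}&=\chk.
\end{align*}
A \emph{run} is a word of instructions obtained by following the program from beginning to end, with no regard to the values of the counters. The runs form a regular language. A run is \emph{legal} if, for each register, no block $\op{Clear}\ \op{Inc}^*\,\op{Dec}^*$ has more $\op{Dec}$'s than $\op{Inc}$'s.

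\begin{lemma}\label{lem:program}
For a run, let $t_j$ be the number of instructions before $\op{Ask}^j$, and let $p_j$ be the number of occurrences of $\op{Pay}^j$.
\begin{enumerate}
\item In a legal run, $p_2\le t_2$ or $p_1\le m_C(t_1)$.
\item Given $n$, we can compute a word ending with $\op{Ask}^1$ with the following property. Given also $N_1\le m_C(n)$, we can compute an extension of it ending with $\op{Ask}^2$ which, given any $N_2$, we can effectively extend to a legal run with $p_1=N_1$ and $p_2=N_2$. The subscripts of the $\pay$ instructions may be chosen at will.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the value of a register be the number of $\op{Inc}$'s minus the number of $\op{Dec}$'s since its last $\op{Clear}$. In a legal run it is never negative. By induction, after each command the value of $\op Z$ is at most that of $\op z$, so no counter becomes negative. Conversely, an execution in which no counter becomes negative gives a legal run, if we empty the registers completely in the loops for $\inc$.

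Consider an execution in which no counter becomes negative. Each $\op{Test}$ begins and ends with $\op s$ and all $\op x_i$ equal to $0$. It increases neither $\op n$, nor $\op m$, nor the sum of all counters. If it preserves the sum, then each $\zero$ was applied to an empty counter. In that case the input was copied exactly and the machine was simulated faithfully, so $\op m\le m_C(\op n)$.

(1) At $\op{Ask}^2$ the sum is at most $t_2$, and $\op n\le t_1$. If $p_2>t_2$, then some $\op{Test}$ preserves the sum. From then on $\op m\le m_C(t_1)$, and so $p_1\le m_C(t_1)$.

(2) Set $\op n=n$. Then set $\op m=N_1$, and make $\op f$ large enough for the halting computation on $(n,N_1)$. Now $\op{Test}$ can be executed any number of times, each time restoring all counters.
\end{proof}

\subsection{The control graph}
Fix a deterministic finite automaton, with a partial transition function, which accepts the runs. As $\op{Check}^1$ occurs only at the end of a run, we may assume that there is a single accepting state $q_\infty$ and that no transition leaves it.

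Replace each transition, labelled $\iota$ say, by a path of four edges through three new states. The second of these edges is \emph{active for} $\iota$. Add a path of two edges from a new state $q_0$, through another new state, to the initial state. Colour the edges of each of these paths alternately $1$ and $0$, starting with $1$. We call all these edges \emph{ordinary}. Consecutive ordinary edges have different colours, and the runs correspond to the ordinary paths from $q_0$ to $q_\infty$.

Let $Q$ be the set of states other than $q_\infty$. Add a \emph{reset edge} to $q_0$ from each $q\in Q\setminus\{q_0\}$. The resulting graph has no edge from a state to itself.

\subsection{The rules}
The \emph{data variables} of $\cS_e$ are the instructions themselves, variables $f_c,g_c,k_c$ for each register, and variables $u_c,w$ for each challenge. For an instruction $\iota$, let $S_\iota$ consist of $\iota$ together with the following variables of its register or challenge:
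\[
g_c\text{ for }\push_c;\qquad k_c,f_c\text{ for }\rd_c;\qquad u_c,w\text{ for }\pay_c;\qquad w\text{ for }\chk.
\]
For the other instructions $S_\iota=\{\iota\}$. If $q$ is an endpoint of an edge active for $\iota$, let $P_q$ be the set of data variables outside $S_\iota$. For the other $q\in Q$, let $P_q$ be the set of all data variables.

The remaining variables are $a$ and $b$, variables $z_q,l_q$ for each $q\in Q$, and variables $y_\eta,h_\eta$ for each edge $\eta$. Put
\begin{align*}
F_q&=\{z_q\}\cup\{y_\eta:\eta\text{ leaves }q\}, & Y&=\{y_\eta:\eta\text{ is an edge}\},\\
Z_q&=\{z_q\}\cup\{h_\eta:\eta\text{ enters }q\}, & H_c&=\{h_\eta:\eta\text{ has colour }c\},\\
L_q&=\{l_q\}\cup\{y_\eta:\eta\text{ is ordinary and leaves }q\}.
\end{align*}
For an edge $\eta$ leaving $q$, let $T_\eta$ be the union of $\{y_\eta\}$ and all $F_p$ such that some edge goes from $p$ to $q$.

The \emph{control rules} are the following, for $q\in Q$.
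\begin{enumerate}[label=(C\arabic*)]
\item $a\le F_q$.
\item $F_q\wedge Y\wedge T_\eta\le h_\eta$, for each $\eta$ leaving $q$.
\item $F_q\wedge Z_q\le b$.
\item $(P_q\vee H_0)\wedge(P_q\vee H_1)\le l_q$.
\item $F_q\wedge L_q\le b$, if $q\ne q_0$.
\item $h_\eta\le\iota$, for each $\eta$ active for $\iota$.
\end{enumerate}
Each register has the following rules.
\begin{enumerate}[label=(R\arabic*)]
\item $\push_c\le g_c\vee\lift_c$.
\item $(f_c\vee g_c)\wedge(f_c\vee\lift_c)\le f_c$.
\item $\rd_c\le k_c\vee\lift_{c+1}$.
\item $(k_c\vee\lift_{c+1})\wedge(k_c\vee f_{c+1})\le f_c$.
\item $(f_0\vee\clr)\wedge(f_0\vee\lift_0)\le b$.
\end{enumerate}
Each challenge has the following rules.
\begin{enumerate}[label=(K\arabic*)]
\item $(w\vee\ask)\wedge(w\vee\fix)\le b$.
\item $u_c\le u_{c+1}\vee w$ and $\chk\le u_0\vee w$.
\end{enumerate}
This completes the definition of $\cS_e$.

\begin{remark*}
Think of $F_q$ as a lock. By (C1), all locks must give way when $a$ changes. A lock gives way through $z_q$, unless (C3) holds $z_q$ fixed because $q$ has just been entered. In that case some $y_\eta$ must be used, and by (C2) this closes the next lock. So $a$ can change only after a walk to $q_\infty$. By (C4) and (C5), touching $P_q$ while at $q$ leaves the reset edge as the only way out.

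In a register, each $\push$ makes (R2) tie an interval of numbers together: a change of $f_c$ in the interval requires a change at its lower end. Consecutive intervals overlap. By (R4), each $\rd$ reaches at least one interval further back, and (R5) forbids it to reach the interval made by $\clr$. In a challenge, (K2) produces a chain of uses which has to be dismantled one $\pay$ at a time.
\end{remark*}

\section{Plays}\label{sec:plays}

We now describe, without reference to stages, the order in which a diagonalization will change the sets.

\begin{definition}\label{def:play}
A \emph{play} is a finite sequence of \emph{moves} $1,2,\dots$. \emph{Position} $0$ is present at the start, and position $j$ is created after move $j$. Move $j$ \emph{changes} some of the variables, each \emph{at} one position $t<j$.

Position $t\le j$ is \emph{$F$-live} after move $j$ if none of the moves $t+1,\dots,j$ has changed a variable of $F$ at a position $\le t$. Let $\tp_j(F)$ be the greatest position $t<j$ which is $F$-live after move $j$, or $-1$ if there is none. Move $j$ \emph{respects} the rule $F_1\wedge\dots\wedge F_r\le H$ if
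\[
\tp_j(H)\le\max_i\tp_j(F_i).
\]
A move \emph{fires $F$ by} $v\in F$ if it changes $v$ at the least position that was $F$-live before the move. In that case $\tp_j(F)=-1$.
\end{definition}

\begin{remark*}
A position stands for a stage at which the computations on all sides of a meet agree. It is $F$-live as long as the computations from $F$ at that stage survive. The inequality says that if $H$ has seen no change since some position, then some side still has a computation from that position or a later one.
\end{remark*}

The \emph{play of a legal run} consists of the following moves, in order.
\begin{enumerate}[label=(P\arabic*)]
\item For each reset edge $\eta$, one move changes $y_\eta$ and $h_\eta$ at $0$.
\item For each edge $\eta$, from $p$ to $q$ say, along the ordinary path of the run:
\begin{enumerate}[label=(\alph*)]
\item if $q\ne q_\infty$, one move fires $F_q$ by $z_q$;
\item one move fires $F_p$ by $y_\eta$ and changes $h_\eta$ at $0$. If $\eta$ is active for $\iota$, this move also \emph{executes} $\iota$.
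\end{enumerate}
\item One move changes $a$ at $0$ and fires every $F_q$ by $z_q$.
\end{enumerate}
In addition, every move but the first changes $b$ at $1$.

To execute $\iota$ is to change $\iota$ at $0$, to change $l_q$ at $0$ for every $q$ with $P_q\cap S_\iota\ne\varnothing$, and to do the following.
\begin{itemize}
\item For $\push_c$, fire $g_c\vee\lift_c$ by $g_c$.
\item For $\rd_c$, let the current block of the register contain $k$ $\op{Inc}$'s. Let $j_1<\dots<j_{2k+2}$ be the moves executing its $\lift$ instructions, including the two in its $\op{Clear}$. Thus move $j_i$ executes $\lift_i$. Number the $\rd$ instructions of the block $2k,2k-1,\dots$, and let the present one have number $i$. Then $i\equiv c\pmod 2$, and $i\ge1$ by legality. Fire $k_c\vee\lift_{c+1}$ by $k_c$, and change $f_c$ at $j_i$.
\item For $\pay_c$ or $\chk$, change $w$ at $j^*+1$, where move $j^*$ executed the $\fix$ of this challenge. For $\pay_c$, also change $u_c$ at $0$.
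\end{itemize}
The only data variables changed are those in $S_\iota$. The play up to the execution of an instruction depends only on the run up to that instruction.

\begin{lemma}\label{lem:play}
In the play of a legal run, every move respects every rule outside \textup{(K2)}.
\end{lemma}

\begin{proof}
Say that a move \emph{touches} a set of variables if it changes one of them. Move $j$ respects a rule if it leaves some $F_i$ untouched, or if $\tp_j(H)=-1$. This disposes of (C1), (C6), (R1) and (R3).

For (C2), a move touching $Y$ changes a single $y_{\eta'}$ and no $z_p$. If it touches $F_q$, then $\eta'$ leaves $q$. If it also touches $T_\eta$, then $\eta'=\eta$, as there is no edge from $q$ to $q$. So $h_\eta$ is changed at $0$. For (C4), a move touching $P_q$ changes $l_q$ at $0$, and no move touches both $H_0$ and $H_1$.

We always have $\tp_j(b)=0$. For a rule with right side $b$ it is therefore enough to find a position below $j$ which is live for one side after move $j$.

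(C3) Only a move changing $z_q$ touches both sides. Let $t$ be the last earlier move which changed $h_\eta$ for an edge $\eta$ entering $q$, or $0$ if there is none. After $t$, and before the next change of $z_q$, the set $F_q$ was fired by a variable of $Y$. This happened when the path left $q$, or in (P1) if $t=0$. Hence all changes of $z_q$ since $t$ are at positions above $t$, and $t$ is $Z_q$-live.

(C5) Only a move (P2)(b) along an edge leaving $q$ touches both sides. Let $t$ be the move (P2)(a) for the edge by which $q$ was last entered. The variable $l_q$ is not changed in moves $t,\dots,j$, because $P_q\cap S_\iota=\varnothing$ if an edge active for $\iota$ has $q$ as an endpoint. Move $j$ changes $y_\eta$ at a position $\ge t$. So $t-1$ is $L_q$-live.

(R2), (R4), (R5) Only an execution of $\rd_c$ touches both sides, where $c=0$ for (R5). Let it have number $i$. From move $j_i$ up to the present move, $g_c$ has been changed only at $\lift_c$-live positions, and these are $\ge j_i$. In the same period $k_0$ and $k_1$ have been changed only at positions $\ge j_{2k+1}$, and $f_0$ and $f_1$ only at positions $\ge j_i$. So $j_i-1$ is live for $g_c\vee k_0\vee k_1\vee f_0\vee f_1$. Since $\tp_j(f_c)=j_i-1$, the move respects (R2) and (R4). If $c=0$ then $i\ge2$, so $j_i-1$ is also $\clr$-live, and the move respects (R5).

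(K1) Only the executions of $\pay_c$ and $\chk$ touch both sides, and they leave position $j^*$ live for $w\vee\fix$.
\end{proof}

\section{Strategies and construction}\label{sec:construction}

This section and the next prove Theorem~\ref{thm:systems}(2). Let $A$ be the r.e.~set to be split. We assume that at most one number enters $A$ at each stage.

\subsection{Requirements and priority tree}
For each $e$ and each $i\in\{0,1\}$ there is a \emph{module} $(e,i)$. It enumerates its own sets $X_v$, one for each variable $v$ of $\cS_e$, and its own set $R$. Within a module we write
\[
C=W_e,\qquad B=D_i\oplus R,\qquad \widehat X_F=B\oplus\bigoplus_{v\in F}X_v.
\]
The intended solution is $\dg x_v=\deg\widehat X_v$. The requirements of the module are
\begin{itemize}
\item $\cN_k$: $X_a\ne\Phi_k(\widehat X_b)$;
\item $\cM_k$: if $\Psi_1(\widehat X_{F_1}),\dots,\Psi_r(\widehat X_{F_r})$ are the same total function, then this function is recursive in $\widehat X_H$.
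\end{itemize}
The $\cM_k$ list all choices of a rule $F_1\wedge\dots\wedge F_r\le H$ outside (K2) and of functionals $\Psi_1,\dots,\Psi_r$. The rules in (K2) will be verified directly.

Each module has its own priority tree $\{\infty,0\}^{<\omega}$, with $\infty$ to the left of $0$. A node of length $k$ acts for $\cN_k$ and guesses the outcome of $\cM_k$. Its \emph{length of agreement} at stage $s$ is the greatest $\ell\le s$ such that the $r$ computations of $\cM_k$ converge and agree on every $n<\ell$.

\subsection{Attempts}
A node works by starting \emph{attempts}. An attempt has a \emph{number} $n$, and its \emph{base} $s_0$ is the stage at which it is started. It makes the moves $1,2,\dots$ of a play at stages $s_1<s_2<\cdots$. Its \emph{height} is the last of $s_0,s_1,\dots$ defined so far. It is \emph{current} until it is \emph{cancelled}, and it never moves after that.

If move $j$ changes $v$ at $t$, and $v$ is not one of the variables $u_c$, then the attempt enumerates $s_t,\dots,s_{j-1}$ into $X_v$. For each challenge put $N=s_{j^*+1}+1$, where move $j^*$ executes $\fix$. This number is known by the end of $\op{Ask}$. The attempt will execute
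\[
\pay_{N-1},\ \dots,\ \pay_1,\ \pay_0
\]
for this challenge, and with the term $\pay_m$ of this list it enumerates $\cmp{s_0,m}$ into $X_{u_m}$. Write $N_1$ and $N_2$ for the values of $N$ in the two challenges.

The attempt follows the play of the run which Lemma~\ref{lem:program}(2) provides for $n$, $N_1$ and $N_2$. When it has executed $\op{Ask}^1$, it is \emph{ready} and pauses. It resumes only if it is declared \emph{permitted}, which requires that the enumeration of $C$ has confirmed $N_1\le m_C(n)$. After its last move it is \emph{finished}. Each attempt makes finitely many moves and enumerates no number below its base.

\subsection{The strategy of a node}
To \emph{initialize} a node is to cancel its attempts. Suppose that $\alpha$ has length $k$ and is visited at stage $s$. If $k=s$, the module stops for this stage. Otherwise we proceed as follows.

\medskip\noindent
$\visit(\alpha)$: Initialize all nodes to the right of $\alpha$, and follow the first case that applies. Only current attempts of $\alpha$ are considered.
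\begin{enumerate}
\item Some attempt is permitted. If it is not finished, it makes its next move.
\item Some ready attempt, with number $n$, has $N_1\le m_C(n)$ confirmed by stage $s$. The one with the least number becomes permitted and makes its next move. The attempts of $\alpha$ with greater numbers are cancelled.
\item All attempts are ready; there may be none. Start a new one, with the least number not in use.
\item The attempt with the greatest number is not ready. It makes its next move if it has moved before, or if $\Phi_k(\widehat X_b;s_0)[s]=0$, where $s_0$ is its base.
\end{enumerate}
We say that $\alpha$ \emph{acts} if an attempt is started or moves. In that case we initialize all proper extensions of $\alpha$, and the module stops for this stage. Suppose that $\alpha$ does not act. If the length of agreement is greater than at all earlier visits to $\alpha\concat\infty$, then $\visit(\alpha\concat\infty)$. Otherwise $\visit(\alpha\concat0)$.

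\subsection{Splitting}
Consider a current attempt with number $n$ of a node $\alpha$ in module $(e,i)$, and let $\alpha$ have been initialized $d$ times. The attempt carries the \emph{label} $(e,i,\alpha,d,n)$ until it is permitted, and the label $(e,i,\alpha,d,\infty)$ afterwards. Order all labels effectively in type $\omega$, with $(e,i,\alpha,d,\infty)$ before every $(e,i,\alpha,d,n)$.

When $x$ enters $A$, we do the following.
\begin{enumerate}[label=(S\arabic*)]
\item Find the least label carried by a current attempt of height $>x$. If it belongs to a module $(e,i)$, put $x$ into $D_{1-i}$. If there is no such label, put $x$ into $D_0$.
\item Suppose that $x$ went into $D_i$. In every module $(e,i)$, \emph{erase} each attempt of height $>x$, whether current or not. That is, cancel it and put its base into $R$.
\end{enumerate}

\begin{remark*}
Some control over $D_i$ is to be expected, since (K2) resembles a critical triple and there are incomplete degrees with no critical triple above them~\cite{CDS}. The labels provide this control. Getting ready has a priority which weakens with $n$, so that a module with $C\le_T D_i$ does no harm. Once permitted, an attempt has a priority independent of $n$.
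\end{remark*}

\subsection{Construction}
At stage $s$, first carry out (S1) and (S2) if a number enters $A$. Then visit the root of each module $(e,i)$ with $e<s$. A computation at stage $s$ is evaluated after (S2) and before any move of that stage.

\section{Verification}\label{sec:verification}

Clearly $A$ is the disjoint union of $D_0$ and $D_1$. The current attempts of a node, in order of their bases, have the numbers $0,1,\dots$ and increasing heights. In each module at most one attempt starts or moves at a given stage, so a number $s_t$ belongs to only one attempt.

\begin{lemma}\label{lem:labels}
Each label is carried by only finitely many attempts.
\end{lemma}

\begin{proof}
We use induction on labels. The attempts that ever carry earlier labels have heights bounded by some $h$. Once $A\res h$ has settled, (S1) ensures that no attempt is erased while it carries the given label. A label $(e,i,\alpha,d,\cdot)$ is not issued after $\alpha$ has been initialized $d+1$ times, so we may assume that this never happens.

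A permitted attempt can then be cancelled only by erasure, and no other attempt of $\alpha$ becomes permitted while it is current. This settles the label $(e,i,\alpha,d,\infty)$. An attempt loses the label $(e,i,\alpha,d,n)$ only when it is erased, or when some attempt receives the earlier label $(e,i,\alpha,d,\infty)$. Both happen finitely often.
\end{proof}

From now on we work in one module $(e,i)$ with $C\nleq_T D_i$.

\begin{lemma}\label{lem:preserve}
Suppose that an attempt $P$ with base $s_0$ moves at stage $s$.
\begin{enumerate}
\item After this move, no attempt with base in $(s_0,s]$ is current.
\item As long as no attempt with smaller base moves and $B$ does not change at or below $s_0$, the only numbers below $s$ which enter $B$ or any $X_v$ are those enumerated by the moves of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $P$ belong to $\alpha$. Since $P$ is still current, no node to the left of $\alpha$ and no proper initial segment of $\alpha$ has acted since $s_0$. The later attempts of all other nodes, including $\alpha$, are cancelled by the end of stage $s$.

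(2) By (1), any other attempt which starts or moves in this period has base $>s$. Suppose that $x$ enters $D_i$. If $x<s$, then $P$ is erased and $s_0$ enters $R$, which is excluded. So $x\ge s$, and every attempt erased on account of $x$ has started or moved after $s$. It is not $P$, so its base is $>s$.
\end{proof}

\subsection{Success of the $\cN$-strategies}
The \emph{true path} is the leftmost path of nodes visited infinitely often.

\begin{lemma}\label{lem:N}
Each node $\alpha$ on the true path is initialized finitely often and acts finitely often, and $\cN_{|\alpha|}$ is satisfied. In particular, the true path is infinite.
\end{lemma}

\begin{proof}
By induction, $\alpha$ is initialized finitely often. Suppose that it acts infinitely often. By Lemma~\ref{lem:labels}, only finitely many of its attempts are ever permitted. None of these stays current forever, for then $\alpha$ would stop acting. So after some stage $s^*$, the node is not initialized and has no current permitted attempt, and its attempts are cancelled only by erasure. By Lemma~\ref{lem:labels} again, it starts attempts with arbitrarily large numbers, and for each $n$ the last attempt with number $n$ is eventually ready and is never cancelled.

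Given $n$, use $D_i$ to find a stage after $s^*$ at which $\alpha$ has a current ready attempt with number $n$, and $D_i$ has settled below its height. This attempt stays current. Case (2) never applies to it, so its $N_1$ exceeds $m_C(n)$. Hence $C\le_T D_i$, a contradiction.

So $\alpha$ acts finitely often. It is left with an attempt $P$, with base $s_0$, which is never cancelled and which either never moves or is finished. Let $k=|\alpha|$. If $P$ never moves, then $s_0\notin X_a$, and $\Phi_k(\widehat X_b;s_0)$ does not converge to $0$.

If $P$ is finished, then $s_0\in X_a$ and $\Phi_k(\widehat X_b;s_0)[s_1]=0$. Attempts with smaller bases do not move after $s_0$, by Lemma~\ref{lem:preserve}(1), so their heights are below $s_0$. A change of $B$ at or below $s_0$ after that stage would therefore erase $P$. Thus Lemma~\ref{lem:preserve}(2) applies forever from $s_1$. The play changes $b$ only at position $1$, so $P$ puts no number below $s_1$ into $X_b$. The computation is preserved.
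\end{proof}

\subsection{Success of the $\cM$-strategies}

\begin{lemma}\label{lem:M}
Every $\cM_k$ is satisfied.
\end{lemma}

\begin{proof}
Suppose that $\Psi_1(\widehat X_{F_1}),\dots,\Psi_r(\widehat X_{F_r})$ are the same total function. Let $\beta$ be the node of length $k$ on the true path. Then $\beta\concat\infty$ is on the true path; call the stages at which it is visited \emph{expansionary}. Fix $s^*$ after which no node to the left of $\beta$ is visited and no initial segment of $\beta$, including $\beta$, acts.

Given $n$, search for an expansionary stage $s>s^*$ with length of agreement $>n$ such that, if $u$ is the greatest use of the $r$ computations on $n$ at stage $s$, then
\begin{enumerate}[label=(\roman*)]
\item $B\res u$ does not change after stage $s$;
\item at stages $\ge s$, no attempt with base $<u$ puts a new number $<s$ into any $X_v$ with $v\in H$.
\end{enumerate}
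These conditions are decidable in $\widehat X_H$. They hold at all large expansionary stages, because the uses settle and the attempts with base below a given bound make finitely many moves in total. Let $y$ be the common value at stage $s$. We show that $y$ is the true value.

Call a stage $\ge s$ \emph{critical} if an attempt with base $<u$ moves at it. There are finitely many critical stages. Such an attempt was started before $s$ and was not cancelled by the visit to $\beta\concat\infty$ at $s$, so its node extends $\beta\concat\infty$. Hence critical stages are expansionary, and at each of them the $r$ computations on $n$ converge and agree.

By (i), the computations of stage $s$ last until the first critical stage, or forever if there is none. It now suffices to prove the following. If the common value is $y$ at a critical stage and at all earlier ones, then some computation with value $y$ lasts until the next critical stage, or forever if there is none.

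Let the attempt $P$ make its move $j$ at the given critical stage $s_j$. Since $s_0<u\le s\le s_j$, there is $t<j$ with $s_t<s\le s_{t+1}$. No variable $u_c$ lies in $H$. So if one of the moves $t+1,\dots,j$ changed a variable of $H$ at a position $\le t$, the first such move would enumerate $s_t$, contrary to (ii). Thus $\tp_j(H)\ge t$.

By Lemma~\ref{lem:play}, there are $m$ and $t'$ with $t\le t'<j$ such that $t'$ is $F_m$-live after move $j$. The stage $s_{t'+1}$ is critical, so $\Psi_m(\widehat X_{F_m};n)[s_{t'+1}]=y$. By liveness, the moves $t'+1,\dots,j$ put no number below $s_{t'+1}$ into $X_v$ for $v\in F_m$. No attempt with a smaller base moves between $s_{t'+1}$ and $s_j$, as $P$ is still current, and none moves after $s_j$ before the next critical stage. By (i) and Lemma~\ref{lem:preserve}(2), the computation lasts as required.
\end{proof}

\begin{lemma}\label{lem:K2}
The rules in \textup{(K2)} are satisfied.
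\end{lemma}

\begin{proof}
Fix a challenge. The first $\pay$ of an attempt enumerates $\cmp{s_0,m}$ for $m=s_{j^*+1}$, and $m$ enters $X_w$ at the same stage. If the attempt executes a $\pay$ at stage $s$, then the number $s$ enters $X_w$ exactly when the attempt executes the next $\pay$ or $\chk$ of this challenge.

So $\cmp{x,m}$ can enter $X_{u_c}$ only at the stage at which $m$ enters $X_w$, or at the stage at which $s$ enters $X_w$, where $s$ is the stage at which $\cmp{x,m+1}$ entered $X_{u_{c+1}}$. The oracle $X_{u_{c+1}}\oplus X_w$ can tell whether these stages exist, and find them. Hence it computes $X_{u_c}$.

A number $x$ can enter $X_{\chk}$ only if some attempt started or moved at stage $x$. Let $s_0$ be its base. Then $x$ can enter only at the stage at which $s$ enters $X_w$, where $s$ is the stage at which $\cmp{s_0,0}$ entered $X_{u_0}$. Hence $X_{\chk}\le_T X_{u_0}\oplus X_w$.
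\end{proof}

By Lemmas~\ref{lem:N}, \ref{lem:M} and~\ref{lem:K2}, the degrees of the sets $\widehat X_v$ form a solution of $\cS_e$ above $\deg D_i$. This proves Theorem~\ref{thm:systems}(2).

\section{Nonexistence of a solution above $C$}\label{sec:nonexistence}

Let $C=W_e$. In this section $(X_v)$ is an arbitrary family of r.e.~sets, each computing $C$, whose degrees satisfy the rules of $\cS_e$. We write $X_F=\bigoplus_{v\in F}X_v$. We shall prove that $X_a\le_T X_b$, which is Theorem~\ref{thm:systems}(1).

\subsection{Markers}
A \emph{clock} is an infinite $C$-recursive set of stages. For $s$ in the clock, \emph{step} $s$ is the passage from $s$ to the next stage $s^+$ of the clock. A variable $v$ \emph{changes below} $m$ at step $s$ if $X_v[s]\res m\ne X_v[s^+]\res m$.

\begin{definition}
An \emph{$F$-marker} is a $C$-recursive function $p(n,s)$, with $C$-recursive domain, such that for each argument $n$:
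\begin{enumerate}
\item $p(n,s)$ is defined on a final segment of the clock, and is nondecreasing and bounded in $s$;
\item $p(n,s^+)=p(n,s)$ unless some $v\in F$ changes below $p(n,s)$ at step $s$.
\end{enumerate}
When such a change occurs, we say that $p(n)$ is \emph{hit} (by $v$) at step $s$.
\end{definition}

Arguments may be tuples. We usually omit the argument and the stage; a marker mentioned in connection with step $s$ is evaluated at stage $s$. A recursive function of the argument alone is an $F$-marker for every $F$.

To \emph{thin} the clock is to replace it by a clock contained in it. Markers remain markers. A marker is hit at a new step exactly when it is hit at one of the old steps that make it up. As markers are nondecreasing, the conclusions of Lemma~\ref{lem:transfer}(2) and Lemma~\ref{lem:companion} below remain true after any further thinning.

\begin{lemma}\label{lem:transfer}
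Let $F_1\wedge\dots\wedge F_r\le H$ be a rule, and let $p_i$ be an $F_i$-marker for each $i$.
\begin{enumerate}
\item The number $\nu(n)$ of steps at which all of $p_1(n),\dots,p_r(n)$ are hit is recursive in $X_H$.
\item After thinning the clock there is an $H$-marker $p$, defined only where all $p_i$ are, such that $p(n)$ is hit whenever a variable in $\bigcap_iF_i$ changes below $\min_ip_i(n)$ at a step where $p(n)$ is defined.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $X_{F_i}$ computes $C$, so it can find a stage $s$ at which its components have settled below $p_i(n,s)$. The marker $p_i(n)$ is not hit from then on. So $\nu$ is finite and is recursive in each $X_{F_i}$. Now apply Lemma~\ref{lem:lachlan} and the rule.

(2) Let $\nu=\Gamma(X_H)$. Choose the $k$th stage $s$ of the new clock so large that, for all $n\le k$, the $p_i(n,s)$ are defined and $\Gamma(X_H;n)[s]$ equals the number of old steps before $s$ counted by $\nu(n)$. From the $n$th new stage on, let $p(n,s)$ be the greatest use of $\Gamma(X_H;n)$ at the new stages from the $n$th up to $s$. This is an $H$-marker. A change as in the statement hits all $p_i(n)$ at one old step. So the value of $\Gamma(X_H;n)$ is different at the next new stage, and $p(n)$ has been hit.
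\end{proof}

We say that the rule \emph{transfers} $p_1,\dots,p_r$ to $p$. If $r=1$, then $p$ is hit whenever $p_1$ is.

\begin{lemma}\label{lem:companion}
Let $\cF$ be a finite family of markers. For each set $G$ of variables there is a $G$-marker $\cmp G$, defined where all members of $\cF$ are, with the following properties.
\begin{enumerate}
\item $\cmp G\ge p$ for each $F$-marker $p\in\cF$ with $F\subseteq G$.
\item If a variable of $G$ changes below both $\cmp G$ and $\max\cF$ at step $s$, then $\cmp G\ge s$ at all later stages. In particular, this is so if a marker $p$ as in \textup{(1)} is hit at step $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $\cmp G=\max\cF$. When $\cmp G$ is hit at step $s$, raise it to the value of $\max\cF$ at $s^+$ if that is larger. If the change was also below $\max\cF$, raise it further to $s$ if that is larger. Since $\max\cF$ is bounded, the second event occurs finitely often, and $\cmp G$ is bounded. Property (1) holds by induction, because $p$ can move only when $\cmp G$ is hit.
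\end{proof}

We call the markers $\cmp G$ the \emph{companions} of $\cF$.

\subsection{Choice of the markers}
We start with the clock $\omega$, and thin it whenever Lemma~\ref{lem:transfer} requires.

\medskip\noindent
\emph{Control.} Rule (C1) transfers $x+1$ to an $F_q$-marker $\gamma_q(x)$, which is hit when $x$ enters $X_a$. From now on the argument is a pair $n=(x,x')$, and $\gamma_q$ ignores $x'$. Let $\cmp G_0$ be the companions of the family consisting of $x'$ and all $\gamma_q$. Rule (C2) transfers $\gamma_q,\cmp Y_0,\cmp{T_\eta}_0$ to an $h_\eta$-marker $\sigma_\eta$. Transferring by (C6) and taking a maximum, we get an $\iota$-marker $\sigma_\iota$ which is hit whenever $\sigma_\eta$ is hit for an edge $\eta$ active for $\iota$. For an additional argument $m$, let $\cmp G^m$ be the companions of the family consisting of $m$ and all $\sigma_\iota$.

\medskip\noindent
\emph{Registers.} For each register we make the following transfers.
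\begin{itemize}
\item (R1) transfers $\sigma_{\push_c}$ to a $(g_c\vee\lift_c)$-marker $\theta_c$.
\item (R2) transfers $\cmp{f_c\vee g_c}^m,\cmp{f_c\vee\lift_c}^m$ to an $f_c$-marker $\varepsilon_c(m)$.
\item (R3) transfers $\sigma_{\rd_c}$ to a $(k_c\vee\lift_{c+1})$-marker $\kappa_c$.
\item (R4) transfers $\kappa_c,\cmp{k_c\vee f_{c+1}}^m$ to an $f_c$-marker $\delta_c(m)$.
\end{itemize}

\medskip\noindent
\emph{Challenges.} For each challenge, (K2) transfers $\sigma_{\chk}$ to a $(u_0\vee w)$-marker $\alpha_0$. It also transfers $m$, viewed as a $u_c$-marker, to a $(u_{c+1}\vee w)$-marker $\xi_c(m)$. At each stage put
\[
\alpha_{i+1}=\xi_i(\alpha_i)\quad(i\in\omega),\qquad N=\cmp{\ask}^0+m_C\bigl(\cmp{\ask}^0\bigr).
\]
This is the one place where the oracle $C$ is needed.

\medskip\noindent
\emph{A bound for the data.} Consider the values
\[
\sigma_\iota,\quad\theta_c,\quad\kappa_c,\quad\varepsilon_c(\theta_c),\quad\delta_{c+1}(\varepsilon_c(\theta_c)),\quad\delta_0(\kappa_0),\quad\cmp{\ask}^0,\quad\alpha_0,\dots,\alpha_N,
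\]
for all instructions, registers and challenges. For fixed $n$, they are eventually all defined and constant. Thin the clock so that they are defined from its $n$th stage on, and let $\mu(n,s)$ be the greatest of them at the stages from the $n$th up to $s$. If no data variable changes below $\mu$ at a step, then none of these values moves. So $\mu$ is a marker for the set of all data variables.

Let $\cmp G_1$ be the companions of the family consisting of $\mu$ and all $\sigma_\eta$. Rule (C4) transfers $\cmp{P_q\vee H_0}_1,\cmp{P_q\vee H_1}_1$ to an $l_q$-marker $\lambda_q$. Let $\cmp G_2$ be the companions of the family consisting of $x'$ and all $\gamma_q,\sigma_\eta,\sigma_\iota,\lambda_q$.

\medskip
Thin the clock one last time, so that at every stage $s$ from the $n$th on, all markers with argument $n$ are defined and
\begin{equation}\label{eq:small}
\mu\le s,\qquad\gamma_q\le s\quad(q\in Q).
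\end{equation}
By Lemma~\ref{lem:transfer}(1), $X_b$ computes for each $n$ a stage $s(n)$, not before the $n$th, from which on
\begin{equation}\label{eq:gate}
\text{for no rule $F\wedge G\le b$ are $\cmp F_2$ and $\cmp G_2$ hit at the same step.}
\end{equation}

Given $x$, use $X_b$ to find $x'$ and a stage $s_*\ge s(x,x')$ of the clock with $\gamma_{q_0}(x,s_*)\le x'$. They exist because $\gamma_{q_0}(x)$ is bounded. We claim that $x$ does not enter $X_a$ after stage $s_*$. This will show that $X_a\le_T X_b$.

Fix $n=(x,x')$, and suppose that $x$ does enter $X_a$ at a step $\ge s_*$. We shall extract a run which contradicts Lemma~\ref{lem:program}(1).

\subsection{The control produces a run}
Call $q\in Q$ \emph{locked} at a stage if $\gamma_q$ is at most each of $\cmp{Z_q}_2$, $\cmp Y_0$, and $\cmp{T_\eta}_0$ for all $\eta$ leaving $q$. These companions are at least $x'$, so $q_0$ is locked at $s_*$.

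\begin{lemma}\label{lem:lock}
Suppose that $q$ is locked at stage $s\ge s_*$, and that $t$ is the first step $\ge s$ at which $\gamma_q$ is hit. Then there is an edge $\eta$, from $q$ to $q'$ say, such that at step $t$ the marker $\gamma_q$ is hit by $y_\eta$ and $\sigma_\eta$ is hit. If $q'\ne q_\infty$, then $\gamma_{q'}$ is not hit at step $t$, and $q'$ is locked at stage $t^+$.
\end{lemma}

\begin{proof}
The state $q$ is still locked at stage $t$. A change of $z_q$ below $\gamma_q$ would hit both $\cmp{F_q}_2$ and $\cmp{Z_q}_2$, contrary to \eqref{eq:gate} for (C3). So $\gamma_q$ is hit by some $y_\eta$. This change is also below $\cmp Y_0$ and $\cmp{T_\eta}_0$, so $\sigma_\eta$ is hit.

Let $q'\ne q_\infty$. Then $\cmp{Z_{q'}}_2$ is hit along with $\sigma_\eta$. By \eqref{eq:gate}, $\gamma_{q'}$ is not hit, so it is at most $t$ at stage $t^+$, by \eqref{eq:small}. By Lemma~\ref{lem:companion}(2), both $\cmp{Z_{q'}}_2$ and $\cmp Y_0$ are at least $t$ at stage $t^+$. So is $\cmp{T_{\eta'}}_0$ for each $\eta'$ leaving $q'$, since $F_q\subseteq T_{\eta'}$.
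\end{proof}

We say that $\eta$ is \emph{taken} at step $t$. Apply the lemma repeatedly, starting from $q_0$ at $s_*$. All the $\gamma_q$ are hit at the step at which $x$ enters $X_a$. So the walk continues until it reaches $q_\infty$, and it does so no later than that step.

Keep only the part of the walk after its last visit to $q_0$. This is an ordinary path $\eta_1,\eta_2,\dots$ from $q_0$ to $q_\infty$, so it spells a run. Number the instructions of the run from $0$. Instruction $i$ has the active edge $\eta_{4i+4}$. Its \emph{round} consists of the steps from the one at which $\eta_{4i+1}$ is taken up to, but not including, the one at which $\eta_{4i+5}$ is taken.

\begin{lemma}\label{lem:round}
Let a round for the instruction $\iota$ begin at stage $\tau$. Then $\sigma_\iota$ is hit during the round, and no data variable outside $S_\iota$ changes below $\mu(n,\tau)$ during the round.
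\end{lemma}

\begin{proof}
The active edge is taken during the round, so $\sigma_\iota$ is hit.

Suppose that our path enters a state $q$ at step $t$ and leaves it by $\eta$ at step $t'$. We claim that $\lambda_q$ is not hit at any step $s\in[t,t']$. By Lemma~\ref{lem:lock}, $\gamma_q$ does not move between the stages $t$ and $t'$. So at step $t'$ the variable $y_\eta$ changes below $t$, and $\cmp{F_q}_2$ is hit. If $\lambda_q$ is hit at step $t'$, then so is $\cmp{L_q}_2$. If it is hit at a step $s\in[t,t')$, then $\cmp{L_q}_2\ge s\ge t$ afterwards, and $\cmp{L_q}_2$ is hit by $y_\eta$ at step $t'$. Either way we contradict \eqref{eq:gate} for (C5). By the choice of $\lambda_q$, it follows that at the steps in $[t,t']$ no variable of $P_q$ changes below
\begin{equation}\label{eq:min}
\min\bigl(\cmp{P_q\vee H_0}_1,\cmp{P_q\vee H_1}_1\bigr).
\end{equation}

For the state $q$ entered by $\eta_{4i+1}$, the set $P_q$ contains all data variables, so \eqref{eq:min} is at least $\mu$. This covers the steps of the round up to and including the one at which $\eta_{4i+2}$ is taken. After that step, markers $\sigma_\eta$ of both colours have been hit at steps $\ge\tau$. So \eqref{eq:min} is at least $\tau\ge\mu(n,\tau)$, for every $q$. Finally, for each of the other three states $q$ of the round, $P_q$ contains all data variables outside $S_\iota$.
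\end{proof}

From now on we treat each round as a single step, as in a thinning. We use \eqref{eq:gate} only through the following consequence, which is unaffected by this: for a rule $F\wedge G\le b$, no variable of $F\cap G$ changes below both $\cmp F_2$ and $\cmp G_2$. By Lemma~\ref{lem:round}, a marker for a set of data variables whose value is at most $\mu$ can be hit, in a round for $\iota$, only by a variable of $S_\iota$.

\subsection{The run is legal}

\begin{lemma}\label{lem:legal}
The run is legal.
\end{lemma}

\begin{proof}
Fix a register, and one of its blocks with $k$ $\op{Inc}$'s. We show that the block has at most $2k$ $\rd$ instructions. Let $\tau_0$ be the first stage of its round for $\clr$, and let $\tau_1<\dots<\tau_{2k}$ be the first stages of its $\push$ rounds. For $i\ge1$ the round at $\tau_i$ is for $\push_i$, and for $i\ge0$ the round after the one at $\tau_i$ is for $\lift_i$. Record the values
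\begin{align*}
\bar\theta_i&=\theta_i\quad\text{and}\quad\bar\varepsilon_i=\varepsilon_i(\bar\theta_i)&&\text{at stage }\tau_{i-1},\text{ for }1\le i\le2k,\\
\bar\varepsilon_{2k+1}&=\kappa_0&&\text{at stage }\tau_{2k}.
\end{align*}
The subscripts of recorded values are not read modulo $2$.

Call $i\le2k$ \emph{intact} as long as $\delta_i(\bar\varepsilon_{i+1})$ has not been hit since $\tau_i$ and, if $i>0$, $\varepsilon_i(\bar\theta_i)$ has not been hit since $\tau_{i-1}$. These are $f_i$-markers. Until they are hit, their values are at most $\mu$ and at most $\tau_i$. So $i$ can cease to be intact only in a round for $\rd_i$, through a change of $f_i$ below $\tau_i$.

\smallskip
(a) \emph{The index $0$ stays intact.} After the rounds for $\clr$ and $\lift_0$, both $\cmp{f_0\vee\clr}_2$ and $\cmp{f_0\vee\lift_0}_2$ are at least $\tau_0$. By (R5), $f_0$ does not change below $\tau_0$ again.

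\smallskip
(b) \emph{If $i>0$ ceases to be intact in a round, then $f_i$ changes below $\bar\varepsilon_i$ in that round.} No round between $\tau_{i-1}$ and $\tau_i$ is for $\push_i$ or $\lift_i$, so $\theta_i=\bar\theta_i$ at stage $\tau_i$. In the round at $\tau_i$ this marker is hit, necessarily by $g_i$. In the next round $\sigma_{\lift_i}$ is hit. By Lemma~\ref{lem:companion}(2), both $\cmp{f_i\vee g_i}^{\bar\theta_i}$ and $\cmp{f_i\vee\lift_i}^{\bar\theta_i}$ are at least $\tau_i$ from then on. So the change of $f_i$ below $\tau_i$ causes $\varepsilon_i(\bar\theta_i)$ to be hit, and this marker still has the value $\bar\varepsilon_i$.

\smallskip
Call $i$ \emph{exposed} if $0,\dots,i$ are all intact and
\[
\kappa_i\le\cmp{k_i\vee f_{i+1}}^{\bar\varepsilon_{i+1}}.
\]
At the start of the first $\rd$ round, $2k$ is exposed, because $\kappa_0$ has not been hit since $\tau_{2k}$ and so equals $\bar\varepsilon_{2k+1}$.

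Suppose that $i$ is exposed at the first stage $\tau$ of a round for $\rd_i$. In this round $\kappa_i$ is hit, necessarily by $k_i$. Hence $\delta_i(\bar\varepsilon_{i+1})$ is hit, and $i$ ceases to be intact. Let $i'\le i$ be the least index which ceases to be intact in this round. Then $i'\equiv i\pmod2$, and $i'>0$ by (a). By (b) and Lemma~\ref{lem:companion}(2),
\[
\cmp{k_{i'-1}\vee f_{i'}}^{\bar\varepsilon_{i'}}\ge\tau
\]
after the round. The marker $\kappa_{i'-1}$ is at most $\tau$ at stage $\tau$, and it is not hit before the next $\rd$ round of the block. That round, if there is one, is for $\rd_{i'-1}$, and $i'-1$ is exposed at its start.

Thus every $\rd$ needs a positive exposed index and lowers it. There are at most $2k$ of them.
\end{proof}

\subsection{The run pays too much}

\begin{lemma}\label{lem:pay}
In the notation of Lemma~\ref{lem:program}, $p_j>t_j+m_C(t_j)$ for $j=1,2$.
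\end{lemma}

\begin{proof}
Let $\tau$ be the first stage of the round for the $\fix$ of challenge $j$. Let $\bar N$ and $\bar\alpha_0,\dots,\bar\alpha_{\bar N}$ be the values of $N$ and $\alpha_0,\dots,\alpha_N$ at stage $\tau$. Then $\bar\alpha_i\le\mu(n,\tau)\le\tau$. The preceding round is for $\ask$ and begins at a stage $\ge t_j$. So $\cmp{\ask}^0\ge t_j$ at stage $\tau$, and $\bar N\ge t_j+m_C(t_j)$.

The variable $w$ does not change below $\mu(n,\tau)$ after stage $\tau$. For the rounds of $\fix$ and the second $\ask$, this is Lemma~\ref{lem:round}. Afterwards $\cmp{w\vee\fix}_2$ and $\cmp{w\vee\ask}_2$ are both at least $\tau$, and (K1) applies.

Let $\rho_i$ be the first round, from $\tau$ on, in which $u_i$ changes below $\bar\alpha_i$. The marker $\alpha_0$ is hit in the round for $\chk$. Its first hit after $\tau$ is a change below $\bar\alpha_0$, and so is due to $u_0$. Hence $\rho_0$ exists. Suppose that $\rho_i$ exists and $i<\bar N$. Then $\xi_i(\bar\alpha_i)$ is hit in round $\rho_i$. Its first hit after $\tau$ is a change below $\bar\alpha_{i+1}$, and so is due to $u_{i+1}$. Hence $\rho_{i+1}$ exists and is not later than $\rho_i$.

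By Lemma~\ref{lem:round}, $\rho_i$ is a round for $\pay_i$. Therefore $\rho_{i+1}$ is strictly earlier than $\rho_i$, and $p_j\ge\bar N+1$.
\end{proof}

Lemmas~\ref{lem:legal} and~\ref{lem:pay} contradict Lemma~\ref{lem:program}(1). So $x$ does not enter $X_a$ after stage $s_*$, and $X_a\le_T X_b$. This completes the proof of Theorem~\ref{thm:systems}.

\subsection{Proof of the main theorem}
Call an r.e.~degree $\dg d$ \emph{exact} if, for every $e$,
\[
\cS_e\text{ has no solution above }\dg d\iff\deg W_e\le\dg d.
\]
The implication from right to left holds for every $\dg d$, by Theorem~\ref{thm:systems}(1). By Theorem~\ref{thm:systems}(2), every r.e.~degree is the join of two exact degrees.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\pi$ be an automorphism of $\cR$ and let $\dg d$ be exact. Choose $e$ with $\deg W_e=\pi(\dg d)$. Then $\cS_e$ has no solution above $\pi(\dg d)$. Since $\pi$ takes solutions to solutions, $\cS_e$ has no solution above $\dg d$. By exactness, $\pi(\dg d)\le\dg d$.

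As $\pi$ preserves joins, $\pi(\dg x)\le\dg x$ for every $\dg x\in\cR$. The same holds for $\pi^{-1}$, which gives $\dg x\le\pi(\dg x)$. So $\pi$ is the identity.
\end{proof}

\begin{remark*}
Splitting the empty set, we see that $\dg0$ is exact. Thus $\cS_e$ has no solution if and only if $W_e$ is recursive. For each $e$ the left side is an $\forall\exists$-sentence about $(\cR,\le)$, so the $\forall\exists$-theory of $\cR$ is $\Sigma^0_3$-hard.
\end{remark*}

\section{Finding the index of a degree}\label{sec:index}

To prove Theorem~\ref{thm:biint} we must express the solvability of $\cS_e$ by a single formula in which $e$ is a variable. Call a relation on $\cR$ \emph{$\Sigma^0_k$} if its index set is $\Sigma^0_k$. Call it \emph{bounded} if all degrees occurring in it lie above one nonzero r.e.~degree.

\begin{theorem}[Nies~\cite{Nies}]\label{thm:nies}
For each $k\ge7$ and each arity, there is one formula which, as its parameters vary, defines in $\cR$ every bounded $\Sigma^0_k$ relation of that arity.
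\end{theorem}

The first half of the next proof is a standard use of such a theorem; compare~\cite{NSS} and~\cite[Chapter~2]{NiesHab}.

\begin{lemma}\label{lem:uniform}
There is an interpretation of $(\omega,+,\times)$ in $\cR$ without parameters for which the relation ``$\dg d>\dg0$ and $\cS_e$ has a solution above $\dg d$'', between numbers $e$ and degrees $\dg d$, is definable without parameters.
\end{lemma}

\begin{proof}
Use the formulas of Theorem~\ref{thm:nies} for $k=7$ to code structures $(M,+,\times)$ with $M\subseteq\cR$ bounded. Call such a structure a \emph{model} if it is isomorphic to $(\omega,+,\times)$. Every interval $[\dg d,\dg0']$ with $\dg0<\dg d<\dg0'$ includes a model. Indeed it is infinite, by density, and $\emptyset^{(4)}$ can list its members in the order of their least indices.

The relations defined by a fixed formula have bounded arithmetical complexity. So there is $k\ge7$ such that the standard part of each coded structure satisfying Robinson arithmetic is $\Sigma^0_k$, and so is the isomorphism between any two models. Apply Theorem~\ref{thm:nies} for this $k$. A coded structure is a model if and only if it satisfies Robinson arithmetic and no coded proper subset contains zero and is closed under successor. This is a first-order condition. Moreover, if two models have a common nonzero lower bound, then the isomorphism between them is coded.

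Now let two models have the nonzero lower bounds $\dg d_1$ and $\dg d_2$. By the Sacks splitting theorem there is a nonzero $\dg c_2\le\dg d_2$ with $\dg d_1\nleq\dg c_2$. By the theorem of~\cite{CLLPY} quoted in the introduction, there is a nonzero $\dg c_1\le\dg d_1$ with $\dg d_1\nleq\dg c_1\vee\dg c_2$. So there is a third model above $\dg c_1\vee\dg c_2$, and it shares a nonzero lower bound with each of the two. Thus the isomorphism between any two models is a composition of two coded isomorphisms, and is uniformly definable. Identifying the elements of all models along these isomorphisms gives the interpretation.

Let $\dg d>\dg0$. Some model $M$ has a nonzero lower bound below $\dg d$. Every finite partial function from $M$ to $[\dg d,\dg0']$ is then a bounded $\Sigma^0_7$ relation. So we can quantify over finite sequences of degrees above $\dg d$, indexed by interpreted numbers. The system $\cS_e$ is recursive in $e$, and the join of a finite set of terms of a sequence is definable as their least upper bound. Hence we can say that some sequence is a solution of $\cS_e$.
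\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:biint}]
Let $\psi(\dg d,e)$ say that either $\dg d=\dg0$, or $W_k\le_T W_e$ for every $k$ such that $\cS_k$ has no solution above $\dg d$. The relation $W_k\le_T W_e$ is arithmetical, so $\psi$ is definable without parameters, by Lemma~\ref{lem:uniform}.

If $\psi(\dg d,e)$ holds, then $\dg d\le\deg W_e$; to see this for $\dg d>\dg0$, take $k$ with $\deg W_k=\dg d$ and use Theorem~\ref{thm:systems}(1). Conversely, if $\dg d$ is exact and $\dg d\le\deg W_e$, then $\psi(\dg d,e)$ holds. Since every degree is the join of two exact degrees,
\[
\dg x\le\deg W_e\iff\exists\dg d_0\,\exists\dg d_1\,\bigl[\dg x=\dg d_0\vee\dg d_1\ \&\ \psi(\dg d_0,e)\ \&\ \psi(\dg d_1,e)\bigr].
\]
The degree of $W_e$ is the greatest $\dg x$ satisfying the right side.
\end{proof}

\end{document}
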